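\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\gep}{\varepsilon}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\sgn}{\operatorname{sgn}}


\title[Sharp criteria for pathwise uniqueness]{Sharp pathwise uniqueness
criteria for equations driven by gamma and stable processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation $dX_t=m(X_{t-})\,dZ_t$, where $Z$ is a
subordinator with logarithmic singularity, such as the gamma process, or
a stable process, not necessarily symmetric. We find a necessary and
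sufficient condition on a modulus of continuity for pathwise uniqueness
to hold for all coefficients with this modulus. For a stable process with
index $\alpha$ and positivity parameter $\rho$, the critical H\"older
exponent is $\min\{1,\,1/\alpha+|2\rho-1|\}$. Below this exponent there
are coefficients with values in $[1,2]$ for which the equation has no
strong solution. For gamma and stable subordinators, and for symmetric
stable processes including Brownian motion, such coefficients exist as
soon as our condition fails.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine how regular a coefficient $m$ has to be in
order to guarantee pathwise uniqueness for
\begin{equation}\label{sde}
X_t=x+\int_0^t m(X_{s-})\,dZ_s,\qquad t\geq 0,
\end{equation}
when $Z$ is a gamma process or a stable process. We recall that a
solution is a c\`adl\`ag process $X$, adapted to a filtration in which
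$Z$ is a L\'evy process, and that it is strong if it is adapted to the
completed filtration of $Z$. Pathwise uniqueness means that two solutions
with the same $x$, the same $Z$ and the same filtration coincide.

Von Renesse, Yor and Zambotti \cite{ryz} proved that the law of the gamma
process, and of all subordinators in a class $(\cL)$ recalled below, is
quasi-invariant under predictable transformations of the jumps. Their
result plays the role of the Girsanov theorem: it solves \eqref{sde} in
law whenever $m$ is bounded above and below by positive constants; see
also \cite{bgss}. It does not tell whether the solution is a function of
the noise. This is obtained in \cite[Theorem 5.1]{ryz} for Lipschitz
coefficients.

The same question has a long history for other noises. Let $\omega$ be a
modulus of continuity of $m$. For Brownian motion, Yamada and Watanabe
\cite{yw} proved pathwise uniqueness if $\int_{0+}\omega^{-2}=\infty$,
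and Barlow \cite{barlow} found non-degenerate counterexamples of any
H\"older order less than $1/2$. For symmetric stable processes with
$\alpha\in\,]1,2[$, the condition $\int_{0+}\omega^{-\alpha}=\infty$ is
sufficient by the work of Komatsu \cite{komatsu} and Bass \cite{bass}.
Bass, Burdzy and Chen \cite{bbc} gave, for symmetric noise,
non-degenerate counterexamples of any order less than
$\min\{1,1/\alpha\}$. For vanishing coefficients see
\cite{zanzotto,bdmz}, and for the Cauchy process see \cite{tsukada}. When
the stable noise is not symmetric, the H\"older criteria of Fu-Li
\cite{fuli}, Li-Mytnik \cite{limy} and Fournier \cite{fournier} require
$m$ to be monotone in a prescribed direction, up to a Lipschitz term. To
our knowledge, the critical exponent for general $m$ was not known.

Here we give an integral test which is necessary and sufficient for all
these noises. We also show that non-degeneracy of $m$ never improves the
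critical exponent. For $(\cL)$-subordinators, stable subordinators and
symmetric stable processes it does not even improve the integral test.

The paper is organized as follows. Uniqueness is proved in section
\ref{s:uniq}. Section \ref{s:crit} contains a general construction of
equations without strong solutions, which is applied to
$(\cL)$-subordinators in section \ref{s:L} and to stable processes in
section \ref{s:stable}.

\subsection{The main result}

The process $Z$ is always of one of the following two types.
\begin{enumerate}
\item[(H1)] $Z$ is a {\it $(\cL)$-subordinator}: it has no drift and its
L\'evy measure is $\nu(dz)=g(z)\,dz$ on $]0,\infty[$, where $g>0$ and,
for some $g_0>0$,
\[
\int_0^1\left|g(z)-\frac{g_0}z\right|dz+\int_1^\infty g(z)\,dz<\infty.
\]
The gamma process corresponds to $g(z)=e^{-z}/z$.
\item[(H2)] $Z$ is {\it stable} with index $\alpha\in\,]0,2]$ and
$\rho=\bbP(Z_1>0)$, i.e.
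\[
\E\left(e^{i\lambda Z_t}\right)=\exp\left(-t\,|\lambda|^\alpha\,
e^{-i\pi\alpha(\rho-1/2)\sgn\lambda}\right).
\]
Here $\rho\in[0,1]$ if $\alpha<1$, $\rho=1/2$ if $\alpha=1$, and
$\rho\in[1-1/\alpha,1/\alpha]$ if $\alpha>1$.
\end{enumerate}
In the stable case we set
\[
\beta:=\alpha-1-\alpha|2\rho-1|,\qquad
\gamma_*:=1-\frac{\beta\vee0}\alpha=
\min\left\{1,\ \frac1\alpha+|2\rho-1|\right\}.
\]
A {\it modulus} is a non-decreasing function $\omega$, positive on
$]0,\infty[$, such that $\omega(0)=\omega(0+)=0$ and
\[
K(r):=\frac{\omega(r)}r
\]
is non-increasing; the last condition holds if $\omega$ is concave. We
denote by $C^\omega$ the set of bounded $m:\R\to\R$ such that
$|m(x)-m(y)|\leq\omega(|x-y|)$ for all $x,y$. We define
\[
I(\omega):=\begin{cases}
\displaystyle\int_0^1\frac1{\log^2(e+K(r))}\,\frac{dr}r
&\text{if $Z$ is a $(\cL)$-subordinator},\\[12pt]
\displaystyle\int_0^1\left(\frac{r^{\gamma_*}}{\omega(r)}\right)^\alpha
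\frac{dr}r&\text{if $Z$ is stable and }\beta\neq0,\\[12pt]
\displaystyle\int_0^1\left(\frac{r}{\omega(r)}\right)^\alpha
\log\frac1r\ \frac{dr}r&\text{if $Z$ is stable and }\beta=0.
\end{cases}
\]

\begin{theorem}\label{main}$ $
\begin{enumerate}
\item If $I(\omega)=\infty$, then for all $m\in C^\omega$ and $x\in\R$
equation \eqref{sde} has a strong solution and pathwise uniqueness holds.
\item If $I(\omega)<\infty$, then pathwise uniqueness fails for $x=0$ and
some $m\in C^\omega$.
\item Let $I(\omega)<\infty$. If $Z$ is stable, not symmetric, and
$\beta\geq0$, suppose moreover that $\omega(r)=r^\gamma$. Then there is a
periodic $m\in C^\omega$ with $1\leq m\leq2$ such that, for every
$x\in\R$, the solution of \eqref{sde} is unique in law, pathwise
uniqueness fails, and no strong solution exists.
\end{enumerate}
\end{theorem}

\noindent Setting $\gamma_*:=1$ for $(\cL)$-subordinators, we obtain at
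once

\begin{cor}\label{holder}
Let $\gamma\in\,]0,1]$. Equation \eqref{sde} has a strong solution for
every $\gamma$-H\"older $m:\R\to[1,2]$ if and only if
$\gamma\geq\gamma_*$. The same equivalence holds for pathwise uniqueness.
\end{cor}

\noindent For instance, if $\alpha\in\,]1,2[$ and all jumps of $Z$ have
the same sign, then $\gamma_*=\min\{1,3/\alpha-1\}$. For such a noise
with $\alpha\leq3/2$, no H\"older exponent less than $1$ is sufficient.

\begin{rem}{\rm
Let $\ell=\log(1/r)$ and consider small $r$. For the gamma process, the
modulus $r\exp(\ell^{\,p})$, $0<p<1$, guarantees pathwise uniqueness if
and only if $p\leq1/2$. For a stable process, $r^{\gamma_*}\ell^{\,p}$,
$p\geq0$, does so if and only if $p\leq1/\alpha$ when $\beta\neq0$, and
$p\leq2/\alpha$ when $\beta=0$. For symmetric $Z$ with
$\alpha\in\,]1,2]$ we have $I(\omega)=\int_0^1\omega^{-\alpha}$. Thus the
conditions of Yamada-Watanabe and Komatsu-Bass cannot be weakened at all,
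even for $1\leq m\leq2$. We leave one point open: for non-symmetric $Z$
with $\beta\geq0$, we do not decide whether the constraint $1\leq m\leq2$
changes the test by lower order factors. }
\end{rem}

\subsection{A comparison with Brownian motion}

The Girsanov theorem solves $dX=b(X)\,dt+dB$ in law for all bounded
measurable $b$, and by a theorem of Zvonkin \cite{zvonkin} the solution
is always strong. Tsirelson's counterexample \cite{tsirelson} needs a
drift depending on the past. The quasi-invariance theorem of \cite{ryz}
shows that the first of these facts has an analogue for the gamma
process. By Theorem \ref{main} the second has none, even for coefficients
which are H\"older continuous of all orders less than $1$; see Corollary
\ref{loss}.

For a symmetric noise, the sign of $m(y)-m(x)$ does not affect the
evolution of the distance between two solutions. For a stable noise with
$\alpha>1$ and $\rho\neq1/2$ it does. A suitably monotone coefficient
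selects the favourable sign, which leads to Fournier's exponent, equal in
our notation to $1/\alpha-|2\rho-1|$. The other sign leads to
$1/\alpha+|2\rho-1|$. The increments of a periodic coefficient have mean
zero, so that both signs occur. We shall nevertheless make the
unfavourable one dominate in $L^\alpha$ at all scales.

Our uniqueness proof follows the scheme of \cite{yw}, and the action of
the generator on powers was already exploited in \cite{fournier}. The
idea of separating two solutions by a coefficient which oscillates at all
scales is due to \cite{barlow,bbc}.

\section{A generalization of the criterion of Yamada-Watanabe}
\label{s:uniq}

We call {\it pair} two solutions $X,Y$ of \eqref{sde} with the same $Z$
and filtration, but possibly different starting points, and we set
\[
U:=Y-X,\qquad V:=m(Y)-m(X).
\]
Let $\cA_v$ be the generator of $vZ$, $v\in\R$. By It\^o's formula
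\begin{equation}\label{ito}
f(U_t)-\int_0^t\cA_{V_s}f(U_s)\,ds
\end{equation}
is a local martingale. Under (H1) this holds for bounded Lipschitz $f$,
and under (H2) for $f\in C^2$ growing at most like a power less than
$\alpha$. If we stop when $U$ leaves a compact interval, then a bounded
Borel $f$ needs this regularity only near the interval. For even $f$ we
have $\cA_vf(-u)=\cA_{-v}f(u)$.

We set $b_*:=0$ under (H1) and $b_*:=\beta\vee0$ under (H2). The letter
$C$ denotes constants which may change from line to line. Point (1) of
Theorem \ref{main} is a consequence of the following

\begin{prop}\label{p:uniq}
Let $I(\omega)=\infty$. There are functions $f_n$, to which \eqref{ito}
applies, uniformly bounded below and such that $f_n(0)=0$,
$f_n(u)\to|u|^{b_*}$ for all $u\neq0$, and
\[
\cA_vf_n(u)\leq\frac1n+C_0\,1_{(u\neq0)},\qquad |v|\leq\omega(|u|).
\]
Here $C_0=\nu(]1,\infty[)$ under (H1) and $C_0=0$ under (H2).
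\end{prop}

We need two lemmas on stable processes. Replacing $(X,Z,m)$ by
$(-X,-Z,m(-\,\cdot))$ if necessary, we assume in the rest of the paper
that $\rho\geq1/2$. We write $\cA_\pm:=\cA_{\pm1}$, so that
$\cA_{\pm v}=v^\alpha\cA_\pm$ for $v\geq0$, and we set
\[
\beta_\pm:=\alpha-1\mp\alpha(2\rho-1).
\]
Then $-1\leq\beta=\beta_+\leq\beta_-\leq1$.

\begin{lemma}\label{l:power}
Let $0<b<\alpha$, with $b<1$ if $\alpha<2$. For $u>0$ we have
$\cA_\pm|\cdot|^b(u)=k_\pm(b)\,u^{b-\alpha}$, where
\[
k_\pm(b)=\frac2\pi\,\Gamma(1+b)\,\Gamma(\alpha-b)\,\sin\frac{\pi b}2\,
\sin\frac{\pi(b-\beta_\pm)}2.
\]
\end{lemma}
\noindent{\it Proof}. For $\alpha=2$ the formula reads $k_\pm(b)=b(b-1)$.
Let $\alpha<2$ and $\vartheta:=\pi\alpha(\rho-1/2)$. For $\gep>0$
\[
(\gep-iu)^b=\frac b{\Gamma(1-b)}\int_0^\infty
\left(1-e^{-\lambda(\gep-iu)}\right)\frac{d\lambda}{\lambda^{1+b}}.
\]
Since $\cA_\pm e^{i\lambda u}=-\lambda^\alpha e^{\mp i\vartheta}
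e^{i\lambda u}$ for $\lambda>0$, we find
\[
\cA_\pm(\gep-iu)^b=\frac{b\,\Gamma(\alpha-b)}{\Gamma(1-b)}\,
e^{\mp i\vartheta}\,(\gep-iu)^{b-\alpha}.
\]
Taking real parts and letting $\gep\searrow0$ gives
\[
\cos\frac{\pi b}2\ \cA_\pm|\cdot|^b(u)=
\frac{b\,\Gamma(\alpha-b)}{\Gamma(1-b)}\,
\cos\left(\frac{\pi(\alpha-b)}2\mp\vartheta\right)u^{b-\alpha}.
\]
The last cosine equals $\sin(\pi(b-\beta_\pm)/2)$, and the reflection
formula for $\Gamma$ yields the result. \qed

\medskip
We set $S(u):=|u|^\beta$ if $\beta>0$, $S(u):=\log|u|$ if $\beta=0$, and
$S:=1$ if $\beta<0$. In all three cases
\begin{equation}\label{IS}
I(\omega)=\int_0^1S(1/r)\,K(r)^{-\alpha}\,\frac{dr}r.
\end{equation}
We fix a smooth even function $\varphi$, non-decreasing on $\R_+$, equal
to $0$ on $[0,1]$ and to $S$ on $[2,\infty[$.

\begin{lemma}\label{l:phi}$ $
\begin{enumerate}
\item $\cA_\pm\varphi(y)\leq C(1+y)^{-1-\alpha}$ for all $y\geq0$.
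\item The same bound holds for $|\cA_+\varphi|$, and also for
$|\cA_-\varphi|$ if $\beta<0$ or $\rho=1/2$. In these cases we set
\[
c_\pm:=\int_0^\infty y^{\alpha\gamma_*}\,\cA_\pm\varphi(y)\,\frac{dy}y.
\]
\item We have $c_+>0$. If $\alpha<1$ or $\rho=1/2$, then $c_++c_->0$.
\end{enumerate}
\end{lemma}
\noindent{\it Proof}. On $]0,\infty[$ we have $\cA_+S=0$ and
$\cA_-S\leq0$, with equality if $\beta<0$ or $\rho=1/2$. Indeed, this is
trivial for $\beta<0$. For $\beta>0$ it is Lemma \ref{l:power} with
$b=\beta$, and for $\beta=0$ we apply that lemma to $(|u|^b-1)/b$ and let
$b\searrow0$. The function $\varphi-S$ is integrable and supported in
$[-2,2]$, and the L\'evy density is at most $C|z|^{-1-\alpha}$. Hence
$|\cA_\pm(\varphi-S)(y)|\leq Cy^{-1-\alpha}$ for $y\geq3$. As
$\cA_\pm\varphi$ is locally bounded, (1) and (2) follow.

For $b>b_*$ close to $b_*$ we have
\[
\int_0^\infty r^b\,\varphi(u/r)\,\frac{dr}r=\mu(b)\,|u|^b,\qquad
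\mu(b):=\int_0^\infty\varphi(y)\,\frac{dy}{y^{1+b}}.
\]
We apply $\cA_\pm$ at $u=1$. By Fubini's theorem and scaling
\[
\int_0^\infty y^{\alpha-b}\,\cA_\pm\varphi(y)\,\frac{dy}y=
\mu(b)\,k_\pm(b).
\]
Since $\alpha-b_*=\alpha\gamma_*$, dominated convergence gives
$c_\pm=\lim_{b\searrow b_*}\mu(b)k_\pm(b)$ in the cases of (2). Now
$\mu(b)$ is equivalent to $(b-\beta)^{-1}$ if $\beta>0$, and to $b^{-2}$
if $\beta=0$. In both cases $c_+>0$ by Lemma \ref{l:power}. If $\beta<0$,
then $\mu(b)\sim b^{-1}$ and
$c_\pm=-\Gamma(\alpha)\sin(\pi\beta_\pm/2)$, so that again $c_+>0$. For
$\rho=1/2$ we have $c_-=c_+$, while for $\alpha<1$
\[
c_++c_-=2\,\Gamma(\alpha)\,\cos\frac{\pi\alpha}2\,
\cos\frac{\pi\alpha(2\rho-1)}2>0.\qed
\]

\medskip\noindent
{\it Proof of Proposition \ref{p:uniq}}. Let first $Z$ be stable. Let
$\chi\geq0$ be smooth, even, non-zero and supported in
$\{1/2\leq|y|\leq1\}$. On $[0,1/4]$ the functions $\cA_\pm\chi$ are
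bounded away from $0$ if $\alpha<2$, while
$\cA_\pm\chi=\cA_\pm\varphi=0$ there if $\alpha=2$. Therefore, for a
large constant $A$, the function $\psi:=\varphi-A\chi$ satisfies
\[
\cA_\pm\psi(y)\leq C(1+|y|)^{-1-\alpha}\,1_{(|y|>1/4)},\qquad y\in\R.
\]
For an interval $E_n=[a_n,e^{-n}]$ with $a_n>0$ we set
\[
f_n(u):=\frac1{N_n}\int_{E_n}\psi(u/r)\,K(r)^{-\alpha}\,\frac{dr}r,
\qquad N_n:=\int_{E_n}S(1/r)\,K(r)^{-\alpha}\,\frac{dr}r.
\]
Then $f_n(0)=0$ and $f_n\geq-A\sup\chi$. For $u\neq0$ we have
$\psi(u/r)/S(1/r)\to|u|^{b_*}$ as $r\searrow0$, hence
$f_n(u)\to|u|^{b_*}$. Since $\omega(|u|)/\omega(r)\leq1+|u|/r$, for
$|v|\leq\omega(|u|)$
\[
\cA_vf_n(u)\leq\frac C{N_n}\int_0^{4|u|}
\left(\frac{\omega(|u|)}{\omega(r)}\right)^\alpha
\left(1+\frac{|u|}r\right)^{-1-\alpha}\frac{dr}r
\leq\frac{C\log5}{N_n}.
\]
By \eqref{IS}, this is at most $1/n$ if $a_n$ is small enough.

Let now $Z$ be a $(\cL)$-subordinator. We replace $\omega(r)$ by
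$\omega(r)+2r$, which keeps $I(\omega)$ infinite. Then $\omega$ is
continuous and strictly increasing, and $K\geq2$. We define
\[
\gep_0:=1,\qquad\omega(\gep_j)=\gep_{j-1},\qquad
\ell_j:=\log\frac{\gep_{j-1}}{\gep_j}=\log K(\gep_j)\geq\log2,\qquad
j\geq1.
\]
On $[\gep_{j+1},\gep_j]$ we have $K(r)\geq K(\gep_j)$ and
$K(r)\geq\gep_j/r$. Hence
\[
\int_{\gep_{j+1}}^{\gep_j}\frac{dr}{r\log^2K(r)}\leq
\int_0^\infty\frac{ds}{(\ell_j\vee s)^2}=\frac2{\ell_j},
\]
so that $\sum_j1/\ell_j=\infty$. Let $F_j(u):=1\wedge(|u|/\gep_j)$. The
quantity
\[
B_j:=\int_0^1\big(F_j(u+vz)-F_j(u)\big)\,\nu(dz)
\]
is non-positive if $|u|\geq\gep_j$, and by (H1) it is always at most
$C\log(1+|v|/\gep_j)$. If $\gep_{k+1}\leq|u|<\gep_k$ with $k\geq1$, and
$|v|\leq\omega(|u|)$, then $|v|\leq\gep_{k-1}$ and
\[
\sum_{j\geq1}\frac{B_j\vee0}{\ell_j}\leq
C\,\frac{\log(1+e^{\ell_k})}{\ell_k}
+C\sum_{j=1}^{k-1}\frac{\gep_{k-1}}{\gep_j}\leq C.
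\]
For $u=0$ and for $|u|\geq\gep_1$ the left hand side vanishes. It is now
enough to take
\[
f_n:=\Big(\sum_{j=n}^N\frac1{\ell_j}\Big)^{-1}
\sum_{j=n}^N\frac{F_j}{\ell_j}
\]
with $N=N(n)$ large. Indeed $0\leq f_n\leq1$, so that the jumps larger
than $1$ contribute at most $C_0\,1_{(u\neq0)}$ to $\cA_vf_n(u)$. \qed

\medskip\noindent
{\it Proof of Theorem \ref{main}, point (1)}. Consider a pair with
$U_0=0$. We localize \eqref{ito} for $f=f_n$ and use Fatou's lemma twice,
to obtain
\[
\E\left(|U_t|^{b_*}\,1_{(U_t\neq0)}\right)\leq
C_0\int_0^t\bbP(U_s\neq0)\,ds.
\]
Either $C_0=0$, or $b_*=0$ and Gronwall's lemma applies. In both cases
$U\equiv0$. Since $m$ is bounded and continuous a solution exists, and it
is strong by the Yamada-Watanabe principle, see \cite{kurtz}. \qed

\begin{rem}{\rm
The proof of uniqueness uses only $|V_s|\leq\omega(|U_s|)$. It therefore
applies also to coefficients $m(t,x)$ as in \cite{ryz}, measurable in $t$
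and with modulus $\omega$ in $x$. }
\end{rem}

\section{A criterion for the absence of strong solutions}\label{s:crit}

We set $J(\lambda):=\log(e+\lambda)$ under (H1) and
$J(\lambda):=\lambda^\alpha$ under (H2). We say that a modulus is {\it
regular}, with exponent $\kappa\geq1/4$, if $\omega(1)\leq1$,
$K(0+)=\infty$ and
\begin{equation}\label{reg}
\omega(\lambda r)\geq\lambda^\kappa\omega(r)\quad
(1\leq\lambda\leq1/r),\qquad
\lim_{r\searrow0}\frac{J(K(r))}{J(1/r)}=0.
\end{equation}
The last condition is automatic under (H2).

Let $\omega$ be regular and $q\in\{1/2,1/4,1/8,\ldots\}$. We denote by
$\Lambda$ the $1$-periodic function which increases linearly from $0$ to
$1$ on $[0,q]$ and decreases linearly to $0$ on $[q,1]$. We set $r_0:=q$,
and we let $r_{k+1}$ be the largest power of $1/2$ such that
$K(r_{k+1})\geq2K(r_k)$. Since $K(r)\leq2K(2r)$, we have
\begin{equation}\label{rk}
r_{k+1}\leq r_k/2,\qquad 2K(r_k)\leq K(r_{k+1})\leq4K(r_k).
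\end{equation}
Our coefficient is the $1$-periodic function
\begin{equation}\label{defm}
m:=1+\frac19\sum_{k\geq0}m_k,\qquad
m_k(x):=\omega(r_k)\,\Lambda(qx/r_k).
\end{equation}
We denote its normalized increments by
\[
W_u(x):=\frac{m(x+u)-m(x)}{\omega(u)},\qquad u>0.
\]
Finally, a {\it test function} is a bounded, continuous and even function
$f$ with $f(0)=0$, non-decreasing on $\R_+$, which on $]0,1[$ is $C^1$
under (H1) and $C^2$ under (H2).

\begin{prop}\label{p:crit}
Let $m$ be given by \eqref{defm}. Suppose that there are a test function
$f$ and a continuous $G:[-1,1]\to\R$ such that
\begin{equation}\label{G1}
\cA_{w\omega(u)}f(u)\geq G(w)-o(1)\quad\text{as }u\searrow0,
\text{ uniformly in }w\in[-1,1],
\end{equation}
\begin{equation}\label{G2}
\liminf_{u\searrow0}\int_0^1G(W_u(x))\,dx>0.
\end{equation}
Then $m$ has all the properties stated in point (3) of Theorem
\ref{main}.
\end{prop}

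\noindent The reason is that $X$ averages the function $G(W_u)$ before the
distance $u$ between two solutions has changed appreciably. We divide the
argument into four lemmas.

\begin{lemma}\label{l:m}
We have $m\in C^\omega$ and $1\leq m\leq2$. Moreover, for $u>0$ small
enough:
\begin{enumerate}
\item $W_u\geq-(2q)^\kappa$ everywhere, and
$W_u\geq\frac1{72}-(2q)^\kappa$ on a subset of $[0,1]$ of measure at
least $q/2$;
\item if $q=1/2$, then $W_u$ has a symmetric distribution on $[0,1]$ and
$\int_0^1W_u^2\,dx\geq144^{-2}$;
\item for fixed $n$, there is a continuous function $\widetilde W_u$ with
$|\widetilde W_u|\leq1$ and $|\widetilde W_u-W_u|\leq2^{-n}$, having a
period $p=p(u)\geq u$ which divides $1$, tends to $0$ with $u$, and
satisfies $K(u)\leq C_{n,q}\,K(p)$.
\end{enumerate}
\end{lemma}
\noindent{\it Proof}. We separate the terms with $r_j\geq u$ from the
others. By \eqref{reg} and \eqref{rk}, for $u\leq1$
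\begin{equation}\label{sum}
\sum_j\omega(r_j)\left(1\wedge\frac u{r_j}\right)\leq
2uK(u)+\frac{\omega(u)}{1-2^{-1/4}}\leq9\,\omega(u).
\end{equation}
The slopes of $m_j$ are $K(r_j)$ and $-qK(r_j)/(1-q)$. Hence
$d_j:=m_j(\cdot+u)-m_j$ satisfies
\[
-\omega(r_j)\left(1\wedge\frac{2qu}{r_j}\right)\leq d_j\leq
\omega(r_j)\left(1\wedge\frac u{r_j}\right).
\]
Together with \eqref{sum} and periodicity, this gives $m\in C^\omega$,
$1\leq m\leq2$ and $W_u\geq-\omega(2qu)/\omega(u)\geq-(2q)^\kappa$.

Let $k$ be such that $r_{k+1}<2u\leq r_k$. Then
$K(r_k)\leq K(u)\leq2K(r_{k+1})\leq8K(r_k)$. If $x$ and $x+u$ lie in the
same interval of increase of $m_k$, then
$d_k(x)=uK(r_k)\geq\omega(u)/8$. This happens on a set of measure
$q(1-u/r_k)\geq q/2$, and (1) follows.

If $q=1/2$ then $m$ is even, so that $W_u(-x-u)=-W_u(x)$. For $i<j$, the
translation by $r_i$ changes the sign of $d_i$ and leaves $d_j$
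invariant. Thus the $d_j$ are orthogonal in $L^2(0,1)$, and the $k$-th
term alone gives (2).

For (3) we keep in $W_u$ only the terms $j\geq k-n$. The others satisfy
$\sum_{j<k-n}|d_j|\leq2^{-n}uK(r_k)\leq2^{-n}\omega(u)$. We can take
$p=r_{k-n}/q$, and $K(u)\leq8\cdot4^nK(qp)\leq8\cdot4^nK(p)/q$. \qed

\medskip
The next lemma uses two known results. Let $(a_s)$ be predictable with
values in $[1,2]$. Under (H2), by \cite{kallenberg}, or by the
Dambis-Dubins-Schwarz theorem if $\alpha=2$, there is a process $Z'$ with
the law of $Z$ such that
\begin{equation}\label{tc}
\int_0^ta_s\,dZ_s=Z'_{\tau_t},\qquad\tau_t:=\int_0^ta_s^\alpha\,ds.
\end{equation}
Under (H1), by \cite[Theorem 1.2, Lemmas 2.2 and 2.3]{ryz},
\begin{equation}\label{qi}
M_t:=\exp\left(g_0\int_0^t\log a_s\,ds\right)
\prod_{s\leq t,\ \Delta Z_s>0}
\frac{a_s\,g(a_s\Delta Z_s)}{g(\Delta Z_s)}
\end{equation}
is a positive martingale with $\E|M_t-1|\leq Ct$, and under
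$M_t\cdot\bbP$ the process $\int a\,dZ$ has on $[0,t]$ the law of $Z$.
The proof in \cite{ryz} rests on the compensation formula, and is valid
in any filtration in which $Z$ is a L\'evy process.

\begin{lemma}\label{l:equi}
Let $m:\R\to[1,2]$ be uniformly continuous. For each $x$, the law of a
solution $(X,Z)$ of \eqref{sde} is unique. Moreover, if $\theta\to0$ and
$\theta J(1/p)\to\infty$, then
\begin{equation}\label{equi}
\frac1\theta\,\E\int_0^\theta\Phi(X_s)\,ds-\frac1p\int_0^p\Phi(y)\,dy
\longrightarrow0,
\end{equation}
uniformly in $x$ and in $p$-periodic Borel functions $\Phi$ with
$|\Phi|\leq1$.
\end{lemma}
\noindent{\it Proof}. We take $a_s=m(X_{s-})$. Under (H1), $M_t$ is a
positive functional of $X$, so that \eqref{qi} determines the law of $X$.
Under (H2) we have $X=x+Z'_\tau$, and $\tau$ is the inverse of
$t\mapsto\int_0^tm(x+Z'_s)^{-\alpha}ds$, so that the same conclusion
holds. Since $Z=\int m(X_{s-})^{-1}dX_s$, the joint law is unique too.

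We claim that $Z_s$ modulo $p$ becomes uniform in total variation when
$s\leq1$ and $sJ(1/p)\to\infty$. Under (H2) this holds because $Z_s/p$
has the law of $s^{1/\alpha}Z_1/p$ and $Z_1$ has a density. Under (H1) we
have $p\to0$ and $\nu(]\sqrt p,1])\sim\frac{g_0}2\log(1/p)$. Hence, with
probability tending to $1$, some jump before time $s$ has size in
$]\sqrt p,1]$. On this event, the size of the first such jump is
independent of the sum of all other jumps. By (H1), its law is within
$o(1)$ in total variation of the probability measure proportional to
$dz/z$ on $]\sqrt p,1]$. The latter has a monotone density bounded by
$C/\sqrt p$, so that modulo $p$ it is within $C\sqrt p$ of the uniform
law. This proves the claim, and therefore \eqref{equi} with $x+Z$ in
place of $X$.

Under (H1) we conclude, since
$|\E\,\Phi(X_s)-\E\,\Phi(x+Z_s)|\leq\E|M_s-1|\leq Cs$. Under (H2) we have
$\sup_{s\leq\theta}|X_s-x|\leq\sup_{s\leq4\theta}|Z'_s|$. Thus, with
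$h:=m(x)^\alpha$, the variable $\sup_{s\leq\theta}|a_s^\alpha-h|$ tends
to $0$ in $L^1$, uniformly in $x$. Up to errors which are $o(\theta)$ in
$L^1$, the integral $\int_0^\theta\Phi(X_s)\,ds$ can then be replaced by
$h^{-1}\int_0^{\tau_\theta}\Phi(x+Z'_s)\,ds$, and the latter by
$h^{-1}\int_0^{h\theta}\Phi(x+Z'_s)\,ds$. This gives \eqref{equi}. \qed

\medskip
For a pair with $|U_0|=u>0$ and for $\eta\in\,]0,1/2]$ we set
\[
\sigma:=\inf\{t\geq0:|U_t-U_0|>\eta u\}.
\]

\begin{lemma}\label{l:exit}
If $m\in C^\omega$, then
$\bbP(\sigma\leq\theta)\leq C_\eta\,\theta\,J(K(u))$ for all $\theta>0$.
\end{lemma}
\noindent{\it Proof}. Let $\chi:\R\to[0,1]$ be smooth, with $\chi(0)=0$
and $\chi=1$ outside $]-1,1[$, and let $f:=\chi((\cdot-U_0)/(\eta u))$.
Then $|\cA_vf|\leq CJ(|v|/(\eta u))$, and $|V_s|\leq2\omega(u)$ for
$s<\sigma$. We apply \eqref{ito} at time $\sigma\wedge\theta$. \qed

\begin{lemma}\label{l:restart}
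Let $m$ be bounded and continuous, $f$ a test function, $c,u_0>0$ and
$\eta\in\,]0,1/2]$. Let $\theta$ be a positive Borel function such that
$u^2/\theta(u)\to0$ as $u\searrow0$. Suppose that for every pair with
$|U_0|=u\in\,]0,u_0[$
\begin{equation}\label{step}
\E\,f\big(U_{\sigma\wedge\theta(u)}\big)\geq f(u)+c\,\theta(u).
\end{equation}
Then pathwise uniqueness fails for every $x$. If $m(0)=0$ and
\eqref{step} is assumed only for pairs with $X\equiv0$, then pathwise
uniqueness fails for $x=0$.
\end{lemma}
\noindent{\it Proof}. We use a standard consequence of Aldous' criterion
and of \cite[Theorem 2.2]{kp}. Suppose that a sequence of triples
$(X,Y,Z)$, with convergent starting points, solves the equations of a
pair up to adapted additive errors which tend to $0$ locally uniformly in
probability. Then it is tight in the Skorohod topology, and its limit
points are pairs. In particular the set of laws of pairs started at
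$(x,y)$ is non-empty and compact, with closed graph in $(x,y)$. It
therefore admits a Borel selection \cite[Section 12.1]{sv}, which allows
us to concatenate pairs at stopping times. Under the second assumption we
select only among pairs with $X\equiv0$.

Decreasing $u_0$, we may assume that $\theta(u)\geq u^2$ on $]0,u_0[$.
Let $\gep<u_0/4$. We start from $X_0=Y_0=x$ and repeat the following step
as long as $|U|<u_0$.
\begin{itemize}
\item If $|U|\leq\gep$, we add $\pm3\gep$ to $Y$, with an independent
fair sign. We call this a kick.
\item Denoting by $u$ the present value of $|U|$, we run a pair for the
time $\sigma\wedge\theta(u)$.
\end{itemize}
After the last step we let the pair run forever.

A kick brings $|U|$ into $[2\gep,4\gep]$, so it does not decrease $f(U)$.
Let $u_1,u_2,\ldots$ be the successive values of $u$. Summing
\eqref{step} we obtain
\[
\E\sum_j\theta(u_j)\leq t_0:=c^{-1}\sup f.
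\]
As $\theta(u_j)\geq\gep^2$, there are a.s. finitely many steps, and their
total duration has mean at most $t_0$. Therefore
\begin{equation}\label{apart}
\bbP\Big(\sup_{t\leq2t_0}|U_t|\geq u_0\Big)\geq\frac12.
\end{equation}
Moreover, the expected number of kicks is at most
$t_0/\inf_{[2\gep,4\gep]}\theta=o(\gep^{-2})$. The partial sums of the
kicks form a martingale, so by Doob's inequality their maximal absolute
value tends to $0$ in $L^2$ as $\gep\searrow0$. Any limit point of
$(X,Y,Z)$ is thus a pair started at $(x,x)$. It has no fixed
discontinuities, so it still satisfies \eqref{apart}. \qed

\medskip\noindent
{\it Proof of Proposition \ref{p:crit}}. Let $4c$ be the lower limit in
\eqref{G2}. We fix $n$ and $\eta$ such that $G$ oscillates by at most $c$
on intervals of length $\eta+\eta^{1/4}+2^{-n}$. With $p=p(u)$ as in
Lemma \ref{l:m}, we set
\[
\theta=\theta(u):=\big(J(1/p)\,J(K(u))\big)^{-1/2}.
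\]
Since $K(u)\leq C_{n,q}K(p)$, \eqref{reg} gives $J(K(u))=o(J(1/p))$.
Moreover $u^2J(1/p)\leq u^2J(1/u)\leq C$. Hence, as $u\searrow0$,
\[
\theta\to0,\qquad\theta J(1/p)\to\infty,\qquad\theta J(K(u))\to0,\qquad
u^2/\theta\to0.
\]
Consider a pair with $|U_0|=u$. Exchanging $X$ and $Y$, we may suppose
that $U_0=u$. For $s<\sigma$ we set $w_s:=V_s/\omega(U_s)\in[-1,1]$. Then
\[
\big|V_s-\omega(u)W_u(X_s)\big|\leq\omega(\eta u)\leq\eta^{1/4}\omega(u),
\qquad\left|\frac{\omega(U_s)}{\omega(u)}-1\right|\leq\eta,
\]
so that $|w_s-\widetilde W_u(X_s)|\leq\eta+\eta^{1/4}+2^{-n}$. By
\eqref{ito} and \eqref{G1}
\[
\begin{split}
\E\,f(U_{\sigma\wedge\theta})-f(u)
&\geq\E\int_0^{\sigma\wedge\theta}
\Big(G\big(\widetilde W_u(X_s)\big)-c-o(1)\Big)\,ds\\
&\geq\E\int_0^\theta G\big(\widetilde W_u(X_s)\big)\,ds
-\theta\,\big(c+o(1)+\bbP(\sigma\leq\theta)\sup|G|\big).
\end{split}
\]
By Lemma \ref{l:exit}, $\bbP(\sigma\leq\theta)=o(1)$. By Lemma
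\ref{l:equi}, the last expectation equals
\[
\theta\left(\int_0^1G(\widetilde W_u)\,dx+o(1)\right)\geq
\theta\,(3c-o(1)).
\]
All these estimates are uniform over pairs. Thus \eqref{step} holds for
small $u$, and pathwise uniqueness fails for every $x$ by Lemma
\ref{l:restart}.

Finally, the law of $(X,Z)$ is unique by Lemma \ref{l:equi}. If one
solution were of the form $X=F(Z)$ with $F$ measurable, then every
solution would satisfy $X=F(Z)$ a.s., and pathwise uniqueness would hold.
Hence there is no strong solution. \qed

\section{Equations driven by $(\cL)$-subordinators}\label{s:L}

In this section we assume (H1) and $I(\omega)<\infty$.

\medskip\noindent
{\it Proof of Theorem \ref{main}, points (2) and (3), under (H1)}. We
first reduce to a regular modulus. For $r\leq1$ we set
\[
K_1(r):=\exp\left(\big(1+\log(1/r)\big)^{2/3}\right),\qquad
\widetilde\omega(r):=c\,r\sqrt{K(r)\wedge K_1(r)},
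\]
and we extend $\widetilde\omega$ by a constant on $[1,\infty[$. The
function $r(K\wedge K_1)(r)$ is non-decreasing, and
$\log K_1(r)=o(\log(1/r))$. Also $I(\widetilde\omega)<\infty$, since
$I(\omega)<\infty$ and $\int_1^\infty s^{-4/3}ds<\infty$. For $c>0$ small
enough, $\widetilde\omega$ is therefore a regular modulus with exponent
$1/2$, and $\widetilde\omega\leq\omega$. We may thus assume that $\omega$
itself is regular.

Let $m$ be given by \eqref{defm} with $q=1/2$, and consider the test
function
\[
f(u):=\int_0^{|u|\wedge1}\frac{dr}{r\,\ell(r)^2},\qquad
\ell:=\log(e+K).
\]
Since $\ell$ is non-increasing, $f$ is a convex function of $\log u$ on
$]0,1]$. Hence
\[
f(y)-f(u)\geq\ell(u)^{-2}\,\log(|y|/u),\qquad 0<u,|y|\leq1.
\]
By (H1), $\nu$ differs from $g_0\,1_{]0,1]}(z)\,dz/z$ by a finite signed
measure. By dominated convergence, the contribution of this measure to
$\cA_{w\omega(u)}f(u)$ is $o(1)$ as $u\searrow0$, uniformly in
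$|w|\leq1$. The functions $(\log|1\pm y|-\log^+y)/y$ are integrable on
$]0,\infty[$, and $\ell(u)\to\infty$. Therefore
\[
\begin{split}
\cA_{w\omega(u)}f(u)&\geq\frac{g_0}{\ell(u)^2}
\int_0^1\log\big|1+wK(u)z\big|\,\frac{dz}z-o(1)\\
&\geq\frac{g_0}2\left(\frac{\log^+(|w|K(u))}{\ell(u)}\right)^2-o(1)
\ \geq\ \frac{g_0}8\,|w|-o(1),
\end{split}
\]
where in the last step we distinguish whether or not
$|w|\geq K(u)^{-1/2}$. This is \eqref{G1} with $G(w)=g_0|w|/8$. Since
$|W_u|\geq W_u^2$, \eqref{G2} follows from point (2) of Lemma \ref{l:m},
and Proposition \ref{p:crit} applies. \qed

\medskip
In particular, the transformations of \cite{ryz} can lose information.

\begin{cor}\label{loss}
Let $\xi$ be a $(\cL)$-subordinator. There is $m:\R\to[1,2]$, H\"older
continuous of every order less than $1$, such that the process
\[
\widehat\xi_t:=\int_0^t\frac{d\xi_s}{m(\xi_{s-})},\qquad t\geq0,
\]
has a law equivalent to that of $\xi$ on every bounded time interval,
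while $\xi$ is not adapted to the completed filtration of $\widehat\xi$.
\end{cor}
\noindent{\it Proof}. We take $m$ as above, with $\omega(r)=rK_1(r)$ for
$r\leq1$. By \cite[Theorem 1.2 and Proposition 2.1]{ryz}, under a locally
equivalent probability measure $\widehat\xi$ is a L\'evy process in the
filtration of $\xi$, with the original law of $\xi$. Then $\xi$ solves
\eqref{sde} with $Z=\widehat\xi$, and this solution cannot be strong.
\qed

\section{Equations driven by stable processes}\label{s:stable}

In this section we assume (H2), $\rho\geq1/2$ and $I(\omega)<\infty$.

\subsection{Construction of a test function}

We recall that $c_\pm$ are defined in Lemma \ref{l:phi}.

\begin{lemma}\label{l:test}
For every $\gep>0$ there are a regular modulus
$\widetilde\omega\leq\omega$, with exponent $\kappa\geq\gamma_*-\gep$,
and a test function $f$ such that, for $u>0$ small enough,
\[
\widetilde\omega(u)^\alpha\,\cA_+f(u)\geq c_+-\gep,
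\]
and also $\widetilde\omega(u)^\alpha\cA_-f(u)\geq c_--\gep$ if $\beta<0$
or $\rho=1/2$.
\end{lemma}
\noindent{\it Proof}. Let $0<\delta\leq\gep\wedge\frac14$, with
$\delta<1-\gamma_*$ if $\gamma_*<1$. For $r\leq1$ we set
\[
L(r):=\frac{r^{\gamma_*}}{\omega(r)},\qquad
\widetilde L(r):=\sup_{0<s\leq1}L(s)
\left(\frac rs\wedge\frac sr\right)^\delta,\qquad
\widetilde\omega(r):=c\,\frac{r^{\gamma_*}}{\widetilde L(r)},
\]
and we extend $\widetilde\omega$ by a constant on $[1,\infty[$. Since
$L\geq L(s)/2$ on $[s/2,s]$,
\[
\widetilde L(r)^\alpha\leq C_\delta\int_0^1L(s)^\alpha
\left(\frac rs\wedge\frac sr\right)^{\alpha\delta}\frac{ds}s.
\]
Hence $\widetilde L$ is finite and, by Fubini's theorem,
$I(\widetilde\omega)<\infty$. By construction
\begin{equation}\label{index}
\lambda^{\gamma_*-\delta}\leq
\frac{\widetilde\omega(\lambda r)}{\widetilde\omega(r)}\leq
\lambda^{\gamma_*+\delta},\qquad1\leq\lambda\leq1/r.
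\end{equation}
The function $\widetilde K(r):=\widetilde\omega(r)/r$ is non-increasing.
This follows from \eqref{index} if $\gamma_*<1$. If $\gamma_*=1$, then
$L$ is non-decreasing, and so is
$\widetilde L(r)=\sup_{\lambda\geq1}L(\lambda r\wedge1)\lambda^{-\delta}$.
Moreover $\widetilde K(0+)=\infty$, because $I(\widetilde\omega)<\infty$.
For small $c$, $\widetilde\omega\leq\omega$ is thus a regular modulus
with exponent $\gamma_*-\delta\geq1/4$.

We now define
\[
F(u):=\int_0^1\varphi(u/r)\,\widetilde K(r)^{-\alpha}\,\frac{dr}r.
\]
By \eqref{IS} and dominated convergence, $F$ is continuous, even,
non-decreasing on $\R_+$ and $C^2$ away from $0$. Also $F(0)=0$, and $F$
grows at most like $|u|^b$ for any $b>b_*$. By Fubini's theorem, scaling
and the substitution $y=u/r$,
\[
\widetilde\omega(u)^\alpha\,\cA_\pm F(u)=\int_u^\infty
\left(\frac{\widetilde\omega(u)}{\widetilde\omega(u/y)}\right)^\alpha
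\cA_\pm\varphi(y)\,\frac{dy}y,\qquad0<u<1.
\]
In the cases of point (2) of Lemma \ref{l:phi}, \eqref{index} gives
\[
\limsup_{u\searrow0}\big|\widetilde\omega(u)^\alpha\cA_\pm F(u)-c_\pm\big|
\leq C\int_0^\infty
\frac{y^{\alpha\gamma_*}\big((y\vee y^{-1})^{\alpha\delta}-1\big)}
{(1+y)^{1+\alpha}}\,\frac{dy}y,
\]
with $C$ independent of $\delta$. This is less than $\gep$ for $\delta$
small. Finally we set $f:=F\wedge F(1)$. Since $F-f$ vanishes on
$[-1,1]$, $\cA_\pm(F-f)$ is bounded on $]0,1/2]$, and its product with
$\widetilde\omega(u)^\alpha$ tends to $0$. \qed

\subsection{Non-degenerate coefficients}

We write $w^\pm$ for the positive and negative parts of $w$. In each case
below, \eqref{G1} holds with a function of the form
\[
G(w)=A_+\,(w^+)^\alpha+A_-\,(w^-)^\alpha.
\]

\medskip\noindent
{\it Proof of Theorem \ref{main}, point (3), under (H2)}. Suppose first
that $\alpha<1$ or $\rho=1/2$. We apply Lemma \ref{l:test} with
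$2\gep<c_++c_-$ and we replace $\omega$ by $\widetilde\omega$. Then
\eqref{G1} holds with $A_\pm=c_\pm-\gep$. We choose $q=1/2$ in
\eqref{defm}. By point (2) of Lemma \ref{l:m}
\[
\int_0^1G(W_u)\,dx=\frac{A_++A_-}2\int_0^1|W_u|^\alpha\,dx\geq
\frac{A_++A_-}{2\cdot144^2}>0,
\]
and Proposition \ref{p:crit} applies.

Suppose now that $\alpha>1$ and $\rho>1/2$, so that $\gamma_*>1/\alpha$.
We claim that, after decreasing $\omega$ to a regular modulus,
\eqref{G1} holds with
\begin{equation}\label{skew}
A_+>0,\qquad\alpha\kappa>1.
\end{equation}
If $\beta<0$, this follows from Lemma \ref{l:test} with $\gep$ small. If
$\beta\geq0$, then by assumption $\omega(r)=r^\gamma$, and
$\gamma<\gamma_*$ since $I(\omega)<\infty$. We choose
$\kappa\in\,]\gamma\vee\alpha^{-1},\gamma_*[$, we replace $\omega$ by
$(r\wedge1)^\kappa$, and we set
\[
b:=\alpha(1-\kappa)\in\,]\beta,\alpha-1[,\qquad f(u):=|u|^b\wedge1.
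\]
By Lemma \ref{l:power}, $\omega(u)^\alpha\cA_\pm f(u)=k_\pm(b)+o(1)$ and
$k_+(b)>0$. This proves the claim, with $A_\pm=k_\pm(b)$.

Notice that $A_\pm$ and $\kappa$ do not depend on $q$. If
$(2q)^\kappa\leq1/144$, point (1) of Lemma \ref{l:m} gives for all small
$u$
\[
\int_0^1G(W_u)\,dx\geq\frac{A_+\,q}{2\cdot144^\alpha}
-|A_-|\,(2q)^{\alpha\kappa}.
\]
By \eqref{skew} the right hand side is positive if $q$ is small enough.
Then \eqref{G2} holds, and we conclude by Proposition \ref{p:crit}. \qed

\subsection{A coefficient vanishing at the origin}

It remains to prove that the integral test is necessary also in the cases
left out of point (3).

\medskip\noindent
{\it Proof of Theorem \ref{main}, point (2), under (H2)}. We apply Lemma
\ref{l:test} with $\gep=c_+/2$, we replace $\omega$ by
$\widetilde\omega$, and we set
\[
m(x):=\tfrac12\,\sgn(x)\,\omega(|x|\wedge1).
\]
Since a modulus is subadditive, $m\in C^\omega$. Consider a pair with
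$X\equiv0$ and $|U_0|=u$ small, and take $\eta=1/2$. For $s<\sigma$
\[
\cA_{V_s}f(U_s)=2^{-\alpha}\,\omega(|U_s|)^\alpha\,\cA_+f(|U_s|)\geq
c_+/8.
\]
Let $\theta(u):=(J(1/u)J(K(u)))^{-1/2}=u^\alpha\omega(u)^{-\alpha/2}$.
Then $u^2/\theta(u)\to0$, and $\bbP(\sigma\leq\theta(u))\to0$ by Lemma
\ref{l:exit}. By \eqref{ito}, inequality \eqref{step} holds for small $u$
with $c=c_+/16$. The second assertion of Lemma \ref{l:restart} concludes
the proof. \qed

\end{document}
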